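# Supercritical self-avoiding walks are Brownian in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Flory [Flo53] made two predictions about long polymers. An isolated chain should be swollen by its self-repulsion. In a dense medium the repulsion should instead be screened, so that a long piece of the chain looks like a simple random walk. The second prediction is the *ideality hypothesis*. It underlies the theory of polymer melts and globules; see [dG79], and [LBG04] for simulations. We prove it for the nearest-neighbour self-avoiding walk on $\mathbb Z^d$, $d\ge3$, throughout the dense phase.

Let $\mu$ be the connective constant of $\mathbb Z^d$, that is, the exponential growth rate of the number of self-avoiding walks. Let $\Omega\subset\mathbb R^d$ be a cube or a bounded smooth domain, with distinct boundary points $a,b$. Put $\Omega_\delta=\Omega\cap\delta\mathbb Z^d$, and let $a_\delta,b_\delta$ be its sites nearest to $a,b$. For $x>0$, let $\gamma_\delta$ be a self-avoiding walk from $a_\delta$ to $b_\delta$ in $\Omega_\delta$, chosen with probability proportional to $x^{|\gamma_\delta|}$, where $|\gamma_\delta|$ is the number of steps.

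**When $x<1/\mu$:** long walks are exponentially penalized, and $\gamma_\delta$ has of order $1/\delta$ steps.

**When $x=1/\mu$:** this is the regime of the isolated chain. The uniform $n$-step walk converges to Brownian motion for $d\ge5$ [HS92]. On the hexagonal lattice, the diameter exponent $3/4$ is obtained in the recent preprint [Ope26]. On $\mathbb Z^3$ the walk is sub-ballistic [DH13, APPP26], and its scaling limit is unknown.

**When $x>1/\mu$:** the walk has positive density [Mad95]. Duminil-Copin, Kozma and Yadin [DKY14] showed that it is space-filling, and pointed out that for $d\ge3$ it is unclear in what sense it might have a scaling limit. Their theorem concerns the set of visited sites. The ideality hypothesis concerns the order in which the sites are visited.

To state our results, choose $U$ uniformly in $\{0,\dots,|\gamma_\delta|\}$ and consider $\delta^{-1}(\gamma_\delta(U+n)-\gamma_\delta(U))$. By compactness, this walk and its set of edges have local limits in law along subsequences $\delta\to0$. Let $(\Gamma,\omega)$ be any such limit. Thus $\Gamma=(\Gamma_n)_{n\in\mathbb Z}$ is a bi-infinite self-avoiding walk contained in the edge set $\omega$.

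**Theorem 1.** *Let $d\ge3$ and $x>1/\mu$. There are constants $0<c<C<\infty$ depending only on $d$ and $x$, a random symmetric matrix $\Sigma$ with $cI\le\Sigma\le CI$, and an independent standard Brownian motion $B$, such that*
$$\big(t^{-1/2}\,\Gamma_{\lfloor st\rfloor}\big)_{s\ge0}\longrightarrow\big(\Sigma^{1/2}B_s\big)_{s\ge0}\qquad\text{as }t\to\infty,$$
*in the sense of finite-dimensional distributions.*

The next result describes how the walk fills space. Each passage through a region is thin, and the region is filled by many passages that are far apart in time.

**Theorem 2.** *Under the same assumptions, $\mathbb E\,\#\{n:|\Gamma_n|\le R\}\le CR^2$ for all $R\ge1$. Almost surely, $\omega$ consists of infinitely many disjoint bi-infinite paths.*

We know of no earlier scaling limit, or value of the size exponent, for this model on $\mathbb Z^3$ at any $x\ge1/\mu$. The matrix $\Sigma$ is constant in each ergodic component of the limit. We do not prove that there is only one component, nor do we prove tightness in the uniform topology; see Section 6.

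The strategy is as follows. We find many small cubes, called switches, in which two passages of the walk can be reconnected in all three ways at no cost. Given everything else, the walk is a uniform Eulerian trail of the graph of switches. Section 2 shows that this graph is as well connected as $\mathbb Z^d$. Section 3 gives exact identities for Eulerian trails. In Section 4 we use them to bound the fluctuations of the orientation of the walk. The bound closes on itself because $\mathbb Z^d$ is transient, and it yields harmonic coordinates. In Section 5, an entropy estimate and an exchange of futures between passages show that these coordinates are asymptotically a martingale along the walk.

Several ingredients adapt earlier ideas. Section 2 combines Kesten's pattern argument [Kes63], the hole filling of [DKY14], and the merging argument of Benjamini and Tassion [BT17]. Determinantal formulas for Eulerian trails are classical; see [MP96], and [Ana26] for a recent use. Lemmas 8 and 10 are related to results on rotor walks by Chan [Cha19] and by Holroyd and Propp [HP10]. Lemma 12 uses Hutchcroft's approach to the ends of spanning forests [Hut18]. The estimate behind Proposition 14 is the $H_{-1}$ condition for divergence-free drifts, as in [KT17].

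## 2. Switches in a box

Fix $d\ge3$ and $x>1/\mu$, rescale the lattice to $\mathbb Z^d$, and write $\gamma$ for the walk. Let $|\cdot|$ be the $\ell^1$ norm, and set
$$\Lambda_r=[-r,r]^d\cap\mathbb Z^d,\qquad D_r=\{y:|y|\le r\},\qquad S_r=\{y:|y|=r\}.$$
An edge is *in* a set if both its endpoints are. Let $\Lambda$ be a box in the domain containing neither endpoint of $\gamma$. A *box measure* on $\Lambda$ is a conditional law of $\gamma$ given the edges not in $\Lambda$. The *strands* of $\Lambda$ are the components of $\gamma\cap\Lambda$.

Fix a large $m_0$, and call the four points $\pm(m_0+1)e_1,\pm(m_0+1)e_2$ *ports*. For each of the three pairings of the ports, fix two disjoint paths realizing it, with interior vertices in $\Lambda_{m_0}$. This is possible because $d\ge3$. By adding detours, we give all six paths the same length.

Let $\mathbb L=(2m_0+3)\mathbb Z^d$. A point $y\in\mathbb L$ is a *switch* if the edges of $\gamma$ meeting the cube $y+\Lambda_{m_0}$ form a translate of one of these three patterns. Changing the pairing at a switch changes neither the number of edges nor the set of switches.

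**Proposition 3.** *Under any box measure on $\Lambda_{4R}$, the following has probability at least $1-C\exp(-R^c)$. If $\gamma$ meets $\Lambda_R$, then it meets $\Lambda_{R/2}$. Every strand of $\Lambda_{2R}$ that meets $\Lambda_R$ passes through a switch. Any two such strands are joined by a chain of strands of $\Lambda_{2R}$ in which consecutive strands share a switch.*

The difficulty is to insert a switch into a dense region without changing the connections. We first show that this is possible when few strands cross the region.

**Lemma 4.** *There is $\kappa>0$ such that the following holds for large $\ell$. Take at most $\kappa\ell^{d-1}$ disjoint paths, and let $K$ be their union with $\Lambda_{4\ell}$. Let $T$ be a set of their endpoints lying outside $\Lambda_{4\ell}$. There are disjoint sets $A,X\subset K\setminus\Lambda_{2\ell}$ such that:*

1. *each path, followed from an endpoint in $T$, stays in $A$ until it meets $X$;*
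2. *any disjoint pairs of points, taken from $X$ and the four ports, can be joined by disjoint paths with interior vertices in $K\setminus(A\cup X\cup\Lambda_{m_0})$.*

**Proof step 1: A crossbar.** In $\Lambda_\ell$, take parallel tracks of length $\ell/2$ starting from the face $\{y_1=\ell\}$. Index them by a $(d-1)$-dimensional grid of mesh 10, with an even number $n\asymp\ell$ of points per side. Since $d\ge3$, any disjoint pairs of neighbouring tracks can be exchanged within a stretch of length 10. Every permutation of such a grid is a product of at most $Cn$ rounds of this kind [ACG94]. So if $n/\ell$ is small, we can bring any prescribed pairs side by side and join them.

Shorten four tracks and connect their starting points to the ports, going around the bundle. Let $W$ be the set of starting points of the other tracks. Then $|W|\ge c\ell^{d-1}$, and any disjoint pairs from $W$ and the ports can be joined disjointly in $\Lambda_\ell\setminus\Lambda_{m_0}$.

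**Step 2: Reaching the crossbar.** In the graph induced on $K\setminus(\Lambda_\ell\setminus W)$, let $X$ be a smallest vertex set separating $T$ from $W$. Let $A$ be the set reachable from $T$ without meeting $X$. We have $|X|\le2\kappa\ell^{d-1}$. By Menger's theorem, $X$ is linked to $W$ by disjoint paths avoiding $A$. Every point of $X$ is in $T$ or adjacent to $A$, so it remains to show that $A\cap\Lambda_{2\ell+1}=\emptyset$.

Put $a(r)=|A\cap\Lambda_r|$. For small $\kappa$, at least half of the outward segments of length $\ell$ starting from $W$ avoid $X$, and hence avoid $A$. The isoperimetric inequality in $\Lambda_r\setminus\Lambda_\ell$ therefore gives
$$a(r)^{1-1/d}\le C|X\cap\Lambda_r|,\qquad 2\ell\le r\le4\ell.$$
The set $(X\setminus\Lambda_{r-1})\cup(A\cap\Lambda_r\setminus\Lambda_{r-1})$ also separates $T$ from $W$. By minimality, $|X\cap\Lambda_{r-1}|\le a(r)-a(r-1)$. Thus
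$$a(r)-a(r-1)\ge c\,a(r-1)^{1-1/d}.$$
If $a(2\ell+1)\ge1$, this forces $a(4\ell)\ge c\ell^d$. For small $\kappa$, that contradicts the isoperimetric bound at $r=4\ell$. ∎

To show that few strands cross a typical region, we need a second surgery, which is allowed to change the connections.

For $z\in\mathbb Z^d$, define the cone $\mathcal C(z)=\{y:|y|=|z|+|y-z|\}$. Suppose $y\in\mathcal C(z)$ and $n=|y-z|\ge1$. Give weight $|y_i-z_i|/n$ to the edge that moves the $i$-th coordinate of $y$ towards $z_i$. These edges lead to $\mathcal C(z)\cap S_{|y|-1}$. The total weight leaving $y$ is 1, and the total weight arriving at a point is at most $1+2d/n$. Taking $z=0$, we get:
$$\text{every }A\subset S_r\text{ has at least }\frac{|A|}{1+2d/r}\text{ neighbours in }S_{r-1}.\tag{1}$$
By Hall's theorem, fewer than $r/(2d)$ points of $S_r$ can always be moved to distinct neighbours in $S_{r-1}$.

**Lemma 5.** *For every $\eta>0$ there are arbitrarily large $r$ with the following property. Any self-avoiding walk with endpoints outside $D_r$ can be changed, using only edges in $D_r$, into a self-avoiding walk with the same endpoints and at most $\eta r^d$ edges in $D_r$.*

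**Proof step 1: A covering by short paths.** Consider a finite bipartite graph with sides $\mathsf U,\mathsf V$ and nonnegative edge weights. Suppose the total weight is 1 at each point of $\mathsf U$ and at most $5/4$ at each point of $\mathsf V$. We claim that $\mathsf U$ can be covered by disjoint paths of the forms $uv$ and $u_1v_1u_2v_2u_3$. (For related statements, see [EF18].)

By shifting weight around cycles, we may assume that the edges of positive weight form a forest. Root each tree in $\mathsf U$. Call $u\in\mathsf U$ *needy* if its subtree has no covering of the required kind. We show, by induction from the leaves, that a needy $u$ is either a leaf, or has just one child, whose unique needy child is a leaf.

In both cases the subtree of $u$, with $u$ removed, can be covered. Also the edge from $u$ to its parent has weight at least $3/4$. Hence a point of $\mathsf V$ has at most one needy child, and a root is not needy.

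For the induction step, if some child of $u$ has no needy child, match it with $u$. If two children have needy children, use the five-vertex path centred at $u$. If $u$ has one child, whose needy child is not a leaf, use the five-vertex path descending from $u$. In each case, match the other children of $u$ to their needy children, if any. Only the two stated cases remain, which proves the claim.

**Step 2: Moving the ends inwards.** Join the endpoints of the walk by an auxiliary edge, and erase all edges in $D_r$. What remains is a family of paths whose ends lie on $S_r$. (If there are no ends, there is nothing to do.)

A covering as in Step 1, between consecutive spheres, lets us move all ends inwards without closing a cycle. Treat its paths one at a time. If a path carries at most two ends, move them to distinct points of $\mathsf V$. If $u_1,u_2,u_3$ are all ends, then one of $u_1,u_3$, say $u_1$, is not currently connected to $u_2$. Add $u_1v_1u_2$ and move $u_3$ to $v_2$.

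Take $r=Nk$, with $N$ large and fixed and $k\to\infty$. Let $z_1,z_2,\dots$ be the points of $k\mathbb Z^d\cap S_{r-dk}$. Their number depends only on $N$, and their cones cover $S_r$. The sets $\mathcal C(z_i)\setminus\bigcup_{j<i}\mathcal C(z_j)$ are disjoint, and the $i$-th is stable under steps towards $z_i$. We may therefore apply Step 1 in each of them separately, until the ends are within distance $8d$ of the points $z_i$. This uses at most $Cr^d/N$ edges, and leaves a number of ends bounded independently of $k$.

By (1), these ends can be continued disjointly down to a sphere of bounded radius. Lemma 4, with a fixed large $\ell$, then joins them in any pairing. Choose a pairing that gives a single cycle, and remove the auxiliary edge. The last stage uses $O(r)$ edges. ∎

**Lemma 6.** *Uniformly over box measures on $\Lambda_{9\ell}$, the probability that more than $\kappa\ell^{d-1}$ strands of $\Lambda_{8\ell}$ meet $\Lambda_{4\ell}$ tends to 0 as $\ell\to\infty$.*

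**Proof.** Suppose this fails along a sequence. Translate by a uniform point of $\Lambda_{8\ell}$ and take a local limit. We obtain a translation-invariant family of disjoint bi-infinite paths.

Let $X_n(e)$ be the displacement in $n$ steps from a directed edge $e$. By the ergodic theorem, $X_n(e)/n$ converges almost surely and in $L^1$ to a velocity $v(e)$, which changes sign when $e$ is reversed. Along a crossing of $\Lambda_{8\ell}\setminus\Lambda_{4\ell}$, telescoping gives $\sum_e|X_n(e)|\ge n(4\ell-2n)$. Hence $v\ne0$ with positive probability. Say this holds for the first coordinate $v_1$.

Orient each path with $v_1\neq0$ so that $v_1>0$. Let $J_r$ be the total displacement in direction $e_1$ of the edges of these paths in $D_r$. Then $\mathbb EJ_r\ge c'r^d$ for some $c'>0$.

Erasing the edges in $D_r$ leaves infinite arms and finite arcs attached to $S_r$. Define
$$\Phi_r=\sum_{\text{arms}}\operatorname{sgn}(v_1)\,y_1,\qquad \Psi_r=\sum_{\text{arcs}}|y_1-y_1'|.$$
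Here $v$ is the outward velocity of an arm, $y$ is its starting point, and $y,y'$ are the ends of an arc. Both quantities are determined outside $D_r$, and $|\Phi_r-J_r|\le\Psi_r$ almost surely.

Take $r$ as in Lemma 5. Given the outside, the probability of having at most $\eta r^d$ edges in $D_r$ is at least some $c(r)>0$. This bound passes to the limit. Consequently $\Phi_r-\Psi_r\le\eta r^d$ almost surely, and so
$$J_r\le\eta r^d+2\Psi_r.$$
We reach a contradiction by proving that $\mathbb E\Psi_r=o(r^d)$.

Arcs contained in $D_{(1+\varepsilon)r}$ contribute at most $C\varepsilon r^d$, since they are disjoint. It suffices to show that the mean number of other arcs is $o(r^{d-1})$. Fix $\zeta$ much smaller than $\varepsilon^2$. Call a directed edge *regular* if $|X_n-nv|\le\zeta(n+r)$ for all $n$, and either $v=0$ or $|v|\ge\sqrt\zeta$. By stationarity, the mean number of irregular edges at $S_r$, divided by $r^{d-1}$, tends to 0 as $r\to\infty$ and then $\zeta\to0$.

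Consider an arc starting with a regular edge. If $v\ne0$, it has at most $4r/\sqrt\zeta$ steps, and stays within $10\sqrt\zeta\,r$ of the segment joining its ends. By convexity it cannot leave $D_{(1+\varepsilon)r}$. If $v=0$, it takes at least $\varepsilon r/(2\zeta)$ steps before leaving that set. By disjointness, at most $C\zeta r^{d-1}$ arcs do so. ∎

We now use that $x>1/\mu$. For large $n$,
$$\text{the walks in }\Lambda_n\text{ between two given opposite corners have total weight at least }e^{cn^d}.\tag{2}$$
See [Mad95, DKY14]; we recall the argument. Apply the unfolding of [HW62] in each coordinate. This gives a fixed rectangular box whose corner-to-corner walks have total weight greater than 2. Chain of order $n$ copies corner to corner. Place of order $n^{d-1}$ such chains in parallel, and join them in series by links of bounded length. Finally, join the two ends to the corners.

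**Lemma 7.** *Under any box measure on $\Lambda_{3d\ell}$, the probability that $\gamma$ meets $\Lambda_{2\ell}$ but not $\Lambda_\ell$ is at most $Ce^{-c\ell^d}$.*

**Proof.** Let $r$ be the distance from the origin to $\gamma$, and put $O=\gamma\cap S_r$. Each point of $O$ has both its neighbours along $\gamma$ in $S_{r+1}$.

If such a neighbour $w$ serves two points $u,u'\in O$, delete $w$. Otherwise there are $2|O|$ such neighbours. By (1), one of them, say $w$, which is joined to $u\in O$, is adjacent to an unvisited point $u'\in S_r$. Replace $wu$ by $wu'$.

In either case it remains to join $u$ to $u'$ through the empty set $D_{r-1}$. Move them inwards disjointly to radius $\ell/2$ using (1). Then continue to opposite corners of $\Lambda_{\ell/(4d)}$, using $O(\ell)$ edges in total, and insert any walk counted in (2). Each resulting walk arises in at most $\ell^C$ ways. The probability is therefore at most $\ell^Ce^{C\ell-c\ell^d}$. ∎

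**Proof of Proposition 3.** Fix a large multiple $\ell$ of $2m_0+3$. A site $y\in\ell\mathbb Z^d$ is *occupied* if $\gamma$ meets $y+\Lambda_\ell$. It is *defective* if the event of Lemma 6 occurs around it, or if it is occupied and has an unoccupied neighbour in $\ell\mathbb Z^d$.

By Lemmas 6 and 7, a site is defective with arbitrarily small probability, even given the walk outside a bounded neighbourhood. A Peierls argument shows that, except with probability $Ce^{-cR^{1/4}}$, all $*$-connected defective clusters in $\Lambda_{3R}$ have diameter at most $R^{1/4}$. Assume this from now on.

Call a site *exterior* if it is neither in such a cluster nor enclosed by one. Every connected set of diameter $CR^{1/4}$ contains an exterior site. The outer boundary of a finite $*$-connected set is connected [Tim13]. Hence a path between exterior sites can be replaced by a path of non-defective sites within distance $CR^{1/4}$ of it. If $\gamma$ meets $\Lambda_R$, all exterior sites of $\Lambda_{2R}$ are therefore occupied. This proves the first assertion.

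Divide $\Lambda_{2R}\setminus\Lambda_R$ into $\lceil2d\log R\rceil$ concentric shells of equal thickness, numbered from the outside. An *$i$-class* is a class of strands of $\Lambda_{2R}$ under connection by switches contained in the shells before the $i$-th. Specify an $i$-class by an endpoint of one of its strands. Colour it red, and colour the other strands blue. We claim that the event

> both colours cross shell $i$, but they share no switch in it

has probability at most $e^{-c\sqrt R}$.

Divide the shell into layers of thickness $R^{1/3}$. In each layer, a path of occupied non-defective sites leads from red to blue. So there are $n=\lfloor\sqrt R\rfloor$ well separated non-defective sites $y$ such that both colours meet $y+\Lambda_{2\ell}$.

At such a site, apply Lemma 4 to the strands of $y+\Lambda_{8\ell}$ meeting $y+\Lambda_{4\ell}$, with $T$ the set of all their endpoints. For each strand visiting $X$ at least twice, replace the part between its first and last visits. Keep its connection, and send one red and one blue strand through a switch at $y$. The endpoints of all strands, and the $i$-classes, are unchanged.

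Do this at any $j$ of the $n$ sites. In the new walk, at most $Cj$ switches in the shell are shared by both colours, and they include the chosen sites. So the new walk has at most $C^j$ preimages, and its weight has changed by a factor at most $C^j$. The probability is at most $C^{2j}/\binom nj$. Taking $j$ to be a small multiple of $n$ proves the claim.

Take a union bound over endpoints and shells. At each shell, the number of classes reaching its inner boundary is then either one, or at most half the previous number. Initially there are at most $CR^{d-1}$ classes, so at most one reaches $\Lambda_R$.

Finally, apply the same count to a single strand with no switch, sending it twice through each inserted switch. This gives the remaining assertion. ∎

## 3. Eulerian trails in a finite network

A *network* is a finite directed graph in which every vertex has two incoming and two outgoing edges. We allow edges with no tail, called *entrances*, and edges with no head, called *exits*.

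Number the two incoming and the two outgoing edges at each vertex. A *state* $\varepsilon=(\varepsilon_v)$ matches them, preserving the numbers if $\varepsilon_v=1$ and exchanging them if $\varepsilon_v=-1$. It decomposes the edges into cycles and *trails* from entrances to exits. We assume that the number $N$ of acyclic states is positive, and let $\mathbb P$ be the uniform law on them. Write $e\to f$ if $f=e$ or $f$ follows $e$ on the same trail.

To *cut* an edge is to replace it by an exit and an entrance. To *freeze* a vertex is to fix its state. It then becomes two points subdividing edges of a smaller network.

Let $P$ be the transition matrix of the random walk on edges, which chooses an outgoing edge uniformly and dies after an exit. Let $\bar P$ be the corresponding matrix on vertices. Put $G=(I-P)^{-1}$ and $g=(I-\bar P)^{-1}$, so that
$$G(e,f)=\mathbf 1_{e=f}+\tfrac12g(\operatorname{head}e,\operatorname{tail}f).\tag{3}$$
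Finally, set
$$L(e,f)=N^{-1}\#\{\text{states with exactly one cycle, which contains }e\text{ and }f\}.$$

**Lemma 8.** *We have $G(e,f)=\mathbb P(e\to f)+L(e,f)$.*

**Proof.** Let $\mathsf a_v$ and $\mathsf b_v$ be the vectors $(1,-1)/\sqrt2$ on the incoming and the outgoing edges of $v$, respectively. The matrix of the successor map in state $\varepsilon$ is
$$\Pi_\varepsilon=P+\sum_v\varepsilon_v\mathsf a_v\mathsf b_v^{\mathsf T}.$$
Every minor of $I-\Pi_\varepsilon$ is affine in each $\varepsilon_v$. Its average over all states is thus the corresponding minor of $I-P$.

The determinant of $I-\Pi_\varepsilon$ is 1 for an acyclic state and 0 otherwise. The $(e,f)$ entry of the adjugate is $\mathbf 1_{e\to f}$ for an acyclic state. If there is exactly one cycle, it is the indicator that $e$ and $f$ lie on it. Otherwise it is 0. Cramer's rule concludes the proof. ∎

We record three consequences.

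- Cutting $e$ multiplies $N$ by $1+L(e,e)=G(e,e)$.
- Since $L$ is positive semidefinite, every real function $\varphi$ on edges satisfies
$$\mathbb E\sum_{\text{trails }\mathfrak s}\varphi(\mathfrak s)^2\le2\langle\varphi,G\varphi\rangle,\qquad\text{where }\varphi(\mathfrak s)=\sum_{e\in\mathfrak s}\varphi(e).\tag{4}$$
- Freeze a given set of vertices in states sampled from $\mathbb P$, and denote the new matrices by $G',L'$. The lemma also holds with subdivided edges, so $\mathbb EG'\le G$ entrywise. Moreover, $\mathbb EL'(e,e)$ is at most the contribution to $L(e,e)$ of cycles visiting an unfrozen vertex.

**Lemma 9.** *Put $T(v,w)=\mathsf b_v^{\mathsf T}G\mathsf a_w$. The probability of prescribed states on a set $A$ of vertices is*
$$2^{-|A|}\det\big(\mathbf 1_{v=w}-\varepsilon_vT(v,w)\big)_{v,w\in A}.$$
*Suppose $n$ exits are joined to entrances, and an acyclic state still exists. Then the new matrix $T'$ satisfies $\sum_{v,w}(T(v,w)-T'(v,w))^2\le4n$.*

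**Proof.** We have $\det(I-\Pi_\varepsilon)=\det(I-P)\det(I-\operatorname{diag}(\varepsilon)T)$. Averaging over the states outside $A$ gives the formula.

Next, $T$ is a contraction. Indeed, let $f=Pf+\sum_v\xi_v\mathsf a_v$. The two terms are orthogonal, and $\|Pf\|^2\le\|f\|^2-\sum_v(\mathsf b_v^{\mathsf T}f)^2$. Hence $\|T\xi\|\le\|\xi\|$. So $T-T'$ has norm at most 2. By the resolvent identity, its rank is at most $n$. ∎

An *arborescence* is a choice of one outgoing edge at each vertex that creates no cycle. Fix an order of the entrances, run through the trails in that order, and record the last edge used to leave each vertex. By the BEST theorem [AB51], this is a bijection from acyclic states to arborescences.

**Lemma 10.** *Fix a set of entrances. Let $u_v$ be the number of times their trails leave $v$ by its first outgoing edge, minus the number of times they leave by the second. For all real $(\xi_v)$,*
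$$\mathbb E\exp\Big(\sum_v\xi_vu_v\Big)\le\exp\Big(3\sum_v\xi_v^2\,g(v,v)\Big).$$

**Proof.** Encode an arborescence by signs $\zeta_v$, with $+1$ for the first edge. Let $\zeta^0$ be obtained by running the chosen trails first, and $\zeta^1$ by running them last, with the same order within each of the two groups. Both are uniform arborescences, and $u=(\zeta^1-\zeta^0)/2$. By Cauchy–Schwarz, it suffices to prove the bound for $\sum_v\xi_v(\zeta_v-\mathbb E\zeta_v)$.

Let $\mathsf Df(v)$ be half the difference of the values of $f$ at the heads of the two outgoing edges, with value 0 at exits. Put $K=\mathsf Dg\operatorname{diag}(\tanh\xi)$. The matrix-tree theorem gives
$$\mathbb E\prod_v(1+\zeta_v\tanh\xi_v)=\det(I-K)\le\exp\big(-\operatorname{Tr}K+\tfrac12\|K\|_{\rm HS}^2\big).$$
The inequality follows by applying $|1-z|\le\exp(-\operatorname{Re}z+|z|^2/2)$ to the eigenvalues. Comparing linear terms gives $-\operatorname{Tr}K=\sum_v\mathbb E\zeta_v\tanh\xi_v$. Also,
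$$\|\mathsf Df\|^2\le\|f\|^2-\|\bar Pf\|^2\le2\langle f,(I-\bar P)f\rangle.$$
Taking $f=g(\cdot,v)$ yields $\|K\|_{\rm HS}^2\le2\sum_v\xi_v^2g(v,v)$. To conclude, use $e^{\xi\zeta}=(1+\zeta\tanh\xi)\cosh\xi$, together with $\cosh\xi\le e^{\xi^2/2}$, $|\tanh\xi-\xi|\le\xi^2$ and $g(v,v)\ge1$. ∎

## 4. The walk in infinite volume

Apply (2) to a macroscopic cube in the domain. The partition function is then at least $e^{c\delta^{-d}}$, whereas walks with at most $n$ steps have total weight at most $e^{Cn}$. Hence
$$\mathbb P(|\gamma_\delta|\ge c|\Omega_\delta|)\to1.\tag{5}$$
Translate the oriented walk by a uniform point of $\mathbb L$ in the rescaled domain. Take a subsequential local limit, and condition it to be non-empty. Call the result $\vec\nu$, and call its unoriented version $\nu$.

A *configuration* is a non-empty union of disjoint bi-infinite self-avoiding paths, again called strands. From now on, stationarity and ergodicity refer to translations by $\mathbb L$. A stationary law is *regular* if it satisfies Proposition 3, with the same constants, around every point. That proposition holds uniformly given the outside of a box. It therefore holds under $\nu$ given the tail $\sigma$-field, which contains the invariant events up to null sets. Thus $\nu$ and almost all its ergodic components are regular.

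### The graph of switches

Let $H$ be the 4-regular graph whose vertices are the switches, and whose edges are the pieces of strands between consecutive switches. Let $\operatorname{len}(e)$ be the number of steps in $e$, counted between midpoints of switch passages. Oriented strands give a directed graph $\vec H$. These graphs include their embedding in $\mathbb Z^d$, but not the pairings at the switches. A switch is *free* if two different strands pass through it.

Call a stationary field *tame* if each of its moments is bounded in terms of $d$, $x$ and its order. We write $\Xi\ge1$ for a tame field, which may change from line to line. Products of tame fields are tame, and so are their sums over balls of tame radius. So is $\sup_y\Xi(y)(1+|y-v|)^{-\eta}$ for a fixed $\eta>0$.

Consider a regular law, and let $v(y)$ be a switch nearest to $y\in\mathbb L$. By Proposition 3, the distances $|v(y)-y|$ and the lengths of edges are tame. For neighbours $y,y'\in\mathbb L$, the switches $v(y),v(y')$ are joined by a path in $H$ of tame diameter. Fix such paths as stationary functions of $H$. In particular, $H$ is connected. Since $\operatorname{len}(e)\le\Xi(v)(1+\operatorname{dist}(e,v))^{1/2}$, its graph balls satisfy
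$$B(v,n)\subset v+\Lambda_{\Xi(v)n^2},\qquad|B(v,n)|\le\Xi(v)n^{2d}.\tag{6}$$

For a finitely supported function $f$ on switches, let $\|f\|_{-1}$ be the supremum of $\langle f,u\rangle$ over finitely supported $u$ with $\sum_{e\in H}|\nabla u(e)|^2\le1$. It is at most the $\ell^2$ norm of any flow on $H$ with divergence $f$.

A flow $\vartheta$ on $\mathbb L$ with divergence $f$ can be sent along the fixed paths. By Cauchy–Schwarz, the resulting flow $\hat\vartheta$ on $H$ satisfies
$$\|f\|_{-1}^2\le\|\hat\vartheta\|^2\le\sum_{y\in\mathbb L}\Xi(y)|\vartheta(y)|^2.\tag{7}$$
We apply this to linear combinations of the unit electrical flows $\vartheta_v$ from $v$ to infinity. They satisfy $|\vartheta_v(y)|\le C(1+|y-v|)^{1-d}$. Since $d\ge3$, the norm $\|\hat\vartheta_v\|$ is tame.

If $\varpi$ is the uniform measure on $n$ switches of $B(v,n)$, then
$$\|\varpi\|_{-1}^2\le\Xi(v)n^{-1/4}.\tag{8}$$
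Indeed, the lattice flow has energy at most $Cn^{2/d-1}\le Cn^{-1/3}$. Within distance $2\Xi(v)n^2$ of $v$, the weights in (7) are at most a tame multiple of $n^{1/12}$. Beyond that distance, use $|\vartheta(y)|\le C|y-v|^{1-d}$.

Let $\Lambda$ be a box made of cells $y+\Lambda_{m_0+1}$, $y\in\mathbb L$. Cutting the edges that leave $\Lambda$ turns the switches of $\vec H$ in $\Lambda$ into a network. Denote its objects by $\mathbb P_\Lambda,G_\Lambda,g_\Lambda,L_\Lambda$. Its Dirichlet form satisfies $\langle u,(I-\bar P)u\rangle\ge\frac18\sum_{e\in H}|\nabla u(e)|^2$. Taking $u=g_\Lambda f'$, we get
$$|\langle f,g_\Lambda f'\rangle|\le8\|f\|_{-1}\|f'\|_{-1}.\tag{9}$$
So $G_\Lambda$ and $g_\Lambda$ increase to finite limits $G$ and $g$, with tame diagonals. By Lemma 9, $\mathbb P_\Lambda$ converges to a law on the states of $\vec H$. We call it the *wired law*.

A *dense phase* is an ergodic regular law on oriented configurations with two properties:

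- given the unoriented configuration, the strands are oriented by independent fair coins;
- given $\vec H$, the states have the wired law.

**Proposition 11.** *For almost every ergodic component of $\nu$, orienting the strands by independent fair coins gives a dense phase.*

We need two lemmas. The first says that a trail rarely returns after a long excursion.

**Lemma 12.** *There is $\alpha\in(0,1)$ such that, under any regular law and for all $\Lambda,e,f,n$,*
$$\mathbb P_\Lambda(e\to f\text{ in at least }n\text{ steps})\le\Xi(e)\Xi(f)n^{-\alpha}.$$
*Cycles with at least $n$ edges contribute at most $\Xi(e)n^{-\alpha}$ to $L_\Lambda(e,e)$.*

**Proof.** Cut $e$ and $f$, taking $f=e$ for the second statement. This multiplies $N$ by at most $G(e,e)G(f,f)$. We must bound the probability, in the cut network, that the trail from $e$ has at least $n$ edges and ends at $e$ or $f$.

Run this trail last in the BEST bijection. Then all its vertices lie in the set $K$ of vertices whose path in the arborescence ends at $e$ or $f$. By (6), it suffices to show that $K$ has depth at least $n$ with probability at most $\Xi(e)\Xi(f)n^{-1/8}$.

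Identify all missing endpoints of edges with a single vertex. By the Markov chain tree theorem [LP16, Section 4.4], the last-exit edges of a stationary random walk, observed when it is at this vertex, form a uniform arborescence. The following update therefore preserves the uniform law. From each entrance, launch a Poisson number of independent random walks, with mean $\tau$. Run them in random order, and replace the chosen edge at each visited vertex by its last-exit edge.

Each exit receives a mean number $\tau$ of walks. So one of them ends at $e$ or $f$ with probability at most $2\tau$. If none does, every path to $e$ or $f$ in the new arborescence is an old path that no walk has visited.

Fix such an old path with $n$ vertices, and let $\varpi$ be uniform on them. Let $V$ be the sum of $\varpi$ along a walk. Summed over the entrances, the expected number of visits to each vertex is 2. Hence $\sum\mathbb EV=2$ and $\sum\mathbb EV^2\le4\langle\varpi,g\varpi\rangle$. By Cauchy–Schwarz, the number of walks hitting the path has mean at least $\tau/\langle\varpi,g\varpi\rangle$. By (8) and (9), this is at least $\tau n^{1/4}/\Xi$, where $\Xi=\Xi(e)\Xi(f)$.

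By (6) there are at most $\Xi n^{2d}$ old paths to consider. The probability is thus at most
$$2\tau+\Xi n^{2d}\exp(-\tau n^{1/4}/\Xi).$$
Take $\tau=n^{-1/8}$. ∎

By Lemma 12, the events $e\to f$ are approximated by local events, uniformly in $\Lambda$. The wired law therefore has the following properties.

**(W1)** The strand leaving a switch $v$ by a given edge returns to $v$ after at least $n$ edges with probability at most $\Xi(v)n^{-\alpha}$.

**(W2)** Changing the state of $v$, on the event that $v$ is free, preserves the law. Indeed, in a finite network this is an involution on the acyclic states in which two different trails visit $v$. We call it a *swap*.

**(W3)** Let $\varphi$ be a finitely supported real function on edges. Let $\bar\varphi$ be obtained by moving each value $\varphi(e)$ to either endpoint of $e$. Then
$$\mathbb E\Big[\sum_{\text{strands }\mathfrak s}\varphi(\mathfrak s)^2\,\Big|\,\vec H\Big]\le C\|\varphi\|^2+C\|\bar\varphi\|_{-1}^2.$$
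This follows from (3), (4) and (9). A different choice of endpoints changes $\bar\varphi$ by at most $\|\varphi\|$ in the norm $\|\cdot\|_{-1}$.

Take $\varphi(e)$ to be the number of steps of $e$, if $e$ comes near $\Lambda_R$, and 0 otherwise. The lattice flow of $\bar\varphi$ at $y$ has $L^4$ norm at most $CR^d(R+|y|)^{1-d}$. So (7) and (W3) give
$$\mathbb E\sum_{\mathfrak s}|\mathfrak s\cap\Lambda_R|^2\le CR^{d+2}.\tag{10}$$

**Lemma 13.** *Consider a regular law on oriented configurations. Suppose that, for each $\Lambda$ and given $\vec H$, the law of the states in $\Lambda$ is a mixture of uniform acyclic laws of networks obtained by joining exits of $\Lambda$ to entrances. Then, given $\vec H$, the states have the wired law.*

**Proof.** There are $O(|\partial\Lambda|)$ exits. Fix a bounded local function. Its expectation is a Lipschitz function of boundedly many entries of $T$, since these entries are bounded by 1. By Lemma 9, the conditional expectations of its translates in $\Lambda$ differ from their $\mathbb P_\Lambda$-expectations by a total of $o(|\Lambda|)$ in absolute value. For translates far from $\partial\Lambda$, the latter are close in $L^1$ to the wired expectations. Stationarity gives the result. ∎

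**Proof of Proposition 11.** In the finite domain, condition on the oriented walk outside the switch cubes of $\Lambda$. The states in $\Lambda$ are then uniform among those creating no cycle. The hypothesis of Lemma 13 involves finitely many laws, determined locally, so it passes to the limit. Thus (W2) holds for $\vec\nu$.

We first show that under $\nu$, the pairing at a switch $v$, given the rest, is uniform among those creating no cycle. Let $\pi$ be this pairing. Let $\pi'$ be the pairing that matches the two incoming ports with each other.

In the finite domain, reversing the part of the walk between its two passages through $v$ is a weight-preserving involution. It exchanges $\pi$ and $\pi'$, and fixes the unoriented walk outside the cube. This symmetry passes to $\vec\nu$. If $v$ is not free, $\pi$ and $\pi'$ are the only allowed pairings, and we are done. If $v$ is free, (W2) also lets us replace $\pi$ by the third pairing while keeping $\pi'$. All six values of $(\pi,\pi')$ are then equally likely.

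The same uniformity holds for any finite set of switches, because any two allowed assignments are connected by allowed single changes (compare [Kot68]). Indeed, at a switch where they differ, each assignment allows at least two of the three pairings. So both can be changed to a common pairing there.

This property passes to ergodic components. Orient the strands of such a component independently. The number of strands through a given finite set of switches does not depend on their pairings. So the hypothesis of Lemma 13 holds again, and the states have the wired law.

Finally, by (10), two distant windows share a strand with probability tending to 0 in the Cesàro sense. The independent orientations therefore preserve ergodicity. ∎

### Harmonic coordinates

For a dense phase, let $\mathbf P$ be the law seen from a typical edge $e_0$ of $\vec H$, that is, the Palm law. It is preserved by every translation-covariant bijection of the edges, in particular by the successor map.

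**Proposition 14.** *In a dense phase there is a function $Y$ from the switches to $\mathbb R^d$, defined up to an additive constant, whose increments $\nabla Y$ are stationary functions of $\vec H$, such that:*

1. *the increments along the two edges leaving a switch sum to zero;*
2. *the matrix $\Sigma=\mathbf E[\nabla Y(e_0)\nabla Y(e_0)^{\mathsf T}]/\mathbf E\operatorname{len}(e_0)$ satisfies $cI\le\Sigma\le CI$;*
3. *the gradient of $v\mapsto Y(v)-v$ is an $L^2$ limit of gradients of stationary square-integrable functions.*

**Proof step 1: Fluctuations of the orientation.** Give each edge of $H$ a reference orientation, as a stationary function of $H$. Let $\sigma_e=\pm1$ indicate its actual orientation. For finitely supported $A$, put
$$\mathcal Q(A)=\mathbb E\Big[\Big(\sum_e\sigma_eA(e)\Big)^2\,\Big|\,H\Big].$$
We claim that there is a tame $W$ such that
$$\mathcal Q(A)\le C\sum_eW(e)A(e)^2.\tag{11}$$

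Put $\varphi=\sigma A$. Since strands are oriented independently, $\mathcal Q(A)=\mathbb E[\sum_{\mathfrak s}\varphi(\mathfrak s)^2\mid H]$. Let $F_e=\hat\vartheta_v$, where $v$ is the reference tail of $e$. The flow $\sum_e\sigma_eA(e)F_e$ has divergence $\bar\varphi$. So (W3) gives, for a constant $K$,
$$\mathcal Q(A)\le K\|A\|^2+K\sum_f\mathcal Q\big(e\mapsto A(e)F_e(f)\big).\tag{12}$$

Split $\vartheta_v$ at a radius large enough that $F_e=F_e^{\rm near}+F_e^{\rm far}$ with $\|F_e^{\rm far}\|^2\le1/(4K)$. This radius can be taken tame, because the tail of (7) beyond distance $r$ has $L^p$ norm at most $C_pr^{2-d}$. Let $n(f)$ be the number of $e$ with $F_e^{\rm near}(f)\ne0$. Then
$$W(e)=1+\sum_fn(f)F_e^{\rm near}(f)^2$$
is tame.

Fix a finite set of edges. Let $M<\infty$ be the best constant in (11) for functions supported on it. In (12), bound the near parts by Cauchy–Schwarz and the far parts by the definition of $M$. This yields $M\le K+2K+M/2$. Hence $M\le6K$, which proves (11).

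**Step 2: The corrector.** Let $\beta(v)$ be a coordinate of the average displacement of the two edges leaving $v$. Let $A$ be that coordinate of the displacement in the reference orientation, restricted to edges with an endpoint in $\Lambda_R$. Moving values to the actual tails gives $\bar\varphi=2\beta$ on $\Lambda_R$. By (11),
$$\mathbb E\|\bar\varphi\|_{-1}^2\le C\,\mathbb E\sum_eA(e)^2\big(1+W(e)\|F_e\|^2\big)\le CR^d.$$
Let $u$ be a stationary function with finite fourth moment. Test $\bar\varphi$ against $u(v)(1-|v|/R)_+$, divide by $R^d$, and let $R\to\infty$. Evaluating functions of switches at the tail of $e_0$, we get
$$|\mathbf E[\beta u]|\le C(\mathbf E|\nabla u|^2)^{1/2}.$$

The matrix $\bar P$ is doubly stochastic, so it is a contraction on stationary functions in every $L^p$. Put $u_\lambda=(\lambda+I-\bar P)^{-1}\beta$. Then
$$\lambda\mathbf Eu_\lambda^2+\tfrac12\mathbf E|\nabla u_\lambda|^2=\mathbf E[\beta u_\lambda].$$
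Thus $\nabla u_\lambda$ is bounded in $L^2$, and $\lambda u_\lambda\to0$ as $\lambda\to0$. By Mazur's lemma, convex combinations of these gradients converge in $L^2$ to a gradient $\nabla\chi$ with $(I-\bar P)\chi=\beta$. Do this for each coordinate, and set $Y(v)=v+\chi(v)$.

Only the lower bound on $\Sigma$ remains. For neighbours $y,y'\in\mathbb L$, the difference $\theta\cdot(Y(v(y'))-Y(v(y)))$ is a sum of increments along a tame path. By Cauchy–Schwarz, its $L^1$ norm is at most $C(\mathbf E|\theta\cdot\nabla Y|^2)^{1/2}$. By item 3, its mean is $\theta\cdot(y'-y)$. Hence $\theta\cdot\Sigma\theta\ge c|\theta|^2$. ∎

## 5. Proof of the main results

Fix a dense phase, and let $\mathbf P_*$ be its law seen from a typical step. It is obtained from $\mathbf P$ by weighting with $\operatorname{len}(e_0)$ and choosing a uniform step of $e_0$. Let $(X_s)$ be the strand through this step, in its natural time.

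**Theorem 15.** *For every bounded random variable $W$, all $0=s_0<\dots<s_l$ and all $\theta_1,\dots,\theta_l\in\mathbb R^d$,*
$$\mathbf E_*\Big[W\prod_{j=1}^le^{i\theta_j\cdot(X_{s_jt}-X_{s_{j-1}t})/\sqrt t}\Big]\longrightarrow\mathbf E_*[W]\prod_{j=1}^le^{-(s_j-s_{j-1})\theta_j\cdot\Sigma\theta_j/2}.$$

**Proof of Theorems 1 and 2 given Theorem 15.** Pass to a further subsequence along which $\vec\nu$ exists and the position of $\gamma(U)$ modulo $\mathbb L$ converges jointly with $(\Gamma,\omega)$. By (5), the limit seen from $\gamma(U)$ has bounded density with respect to $\vec\nu$ seen from a typical step. Replacing the orientation of the root strand by a fair coin costs a factor at most 2.

By Proposition 11, the law of $(\Gamma,\omega)$ therefore has density at most $C$ with respect to a mixture of the laws $\mathbf P_*$ of dense phases. Apply Theorem 15 in each phase, with $W$ equal to this density. Together with Proposition 14, this proves Theorem 1.

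The first assertion of Theorem 2 follows from (10) and stationarity. If a dense phase had finitely many strands, the left side of (10) would be of order $R^{2d}$. This is impossible for $d\ge3$. ∎

It remains to prove Theorem 15. Since $H$ is connected and there is more than one strand, every strand has a free switch. By the ergodic theorem along the strand, the frequency $q$ of free switches on it is almost surely positive.

Averages along a strand of an integrable function of $(\vec H,e)$ converge to its $\mathbf P$-mean. Indeed, the forward and backward averages have the same limit. By (W2), this limit agrees on any two strands sharing a switch. It is thus common to all strands, and constant by ergodicity.

Fix $\theta\in\mathbb R^d$ and $\lambda>0$. Constants may now depend on them. Put
$$\varsigma=\theta\cdot\Sigma\theta,\qquad h(v)=e^{i\theta\cdot Y(v)/\sqrt t},\qquad\varphi(f)=t^{-1/2}h(\operatorname{tail}f)\,\theta\cdot\nabla Y(f).$$
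The function $\varphi$ takes opposite values on the two edges leaving a switch.

Place independent Poisson *clocks* along the edges of $\vec H$, at rate $\lambda/t$ per unit length. Given an edge $e$, follow its strand from the head of $e$ until the first clock. Let $\tau$ be the time this takes, and let $f_1,\dots,f_\ell$ be the edges entered. Let $h_s$ be the value of $h$ at the head of the edge being traversed at time $s$, with $h_0=h(\operatorname{head}e)$. Define
$$D(e)=\sum_{n\le\ell}\varphi(f_n),\qquad\Delta(e)=\frac1{h_0}\Big(h_\tau-h_0+\frac{\varsigma}{2t}\int_0^\tau h_s\,ds\Big).$$
For Brownian motion with covariance $\Sigma$, the analogue of $\Delta$ would have mean zero given the past. Note that $|\Delta|\le2+C\tau/t$, so $\Delta$ is bounded in every $L^p$.

**Lemma 16.** *As $t\to\infty$, $\mathbf E|\Delta(e_0)-iD(e_0)/h_0|\to0$. Moreover, the maximum modulus of the partial sums of $D(e_0)$ is uniformly integrable.*

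**Proof.** Given the configuration, $\ell$ is dominated by a geometric variable of mean $O(t)$. Taylor's formula gives
$$h(\operatorname{head}f)-h(\operatorname{tail}f)=i\varphi(f)-\frac{h(\operatorname{tail}f)}{2t}(\theta\cdot\nabla Y(f))^2+\text{error}.$$
The error has $L^1$ norm $o(1/t)$, because $\nabla Y\in L^2$. The first-order formula bounds every partial sum of $D$ by $2+t^{-1}\sum_{n\le\ell}(\theta\cdot\nabla Y(f_n))^2$. This is uniformly integrable by stationarity.

It remains to replace $(\theta\cdot\nabla Y)^2$ by $\varsigma\operatorname{len}$. Their difference has mean zero, so its averages along the strand tend to 0 in $L^1$. Divide the sum into blocks of a fixed large number of edges. As $t\to\infty$, the function $h$ is asymptotically constant on each block. The last, incomplete block contributes $o(t)$ in $L^1$. Now let the block size tend to infinity. ∎

Let $e_1,e_2,\dots$ be the edges following $e_0$. Let $w_j$ be the tail of $e_j$, and let $e_j'$ be the other edge leaving $w_j$. Both $e_0\mapsto e_j$ and $e_0\mapsto e_j'$ preserve $\mathbf P$.

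Choose integers $k\ll m\ll R$, each of the order of a positive power of $t$, such that
$$R^{2d}\le t^{1/4},\qquad m^{2d}R^{-\alpha}\le k^{-2},\qquad k^2m^{-\alpha}\to0.\tag{13}$$
To do so, choose the exponent of $R$ first, then that of $m$, then that of $k$. The core of the proof is a law of large numbers for the futures of the strands that meet a given strand.

**Proposition 17.** *As $t\to\infty$,*
$$\frac1m\sum_{j=1}^m\mathbf 1_{\{w_j\text{ is free}\}}\,\Delta(e_j')\longrightarrow0\qquad\text{in }L^1(\mathbf P).$$

**Proof.** Declare each edge a *seed*, independently, with probability $p=1/(tk^{3/2})$. Give each seed independent uniform indices $j_1,\dots,j_k\in\{1,\dots,m\}$. The *group* of a seed $e_0$ is $\{e'_{j_1},\dots,e'_{j_k}\}$.

Let $Z$ consist of all edges that belong to a group or carry a clock. An edge belonging to several groups stays in $Z$, but is removed from these groups. For $z\in Z$, let $\tilde D(z)$ be the sum of $\varphi$ over the edges following $z$, up to and including the next edge of $Z$.

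**Step 1: An entropy estimate.** We show that, for a typical seed,
$$\frac1k\Big|\sum_{z\in\text{group}}\tilde D(z)\Big|\longrightarrow0\quad\text{in probability.}\tag{14}$$

Fix $t$ and a large box $\Lambda$. Condition on $\vec H$, the clocks, the seeds and their indices, and sample the states from $\mathbb P_\Lambda$. Ignore seeds within graph distance $R$ of the boundary, and stop the sums $\tilde D$ at exits.

Freeze all switches within graph distance $R$ of a seed or a clock. This determines $Z$ and the groups. Let $\mathbb Q$ be the uniform acyclic law after also cutting $Z$. The actual conditional law is $\mathbb Q$ conditioned on an event of some probability $e^{-\mathcal H}$. Cut the edges one at a time, and recall that cutting decreases Green functions. Lemma 8 gives
$$\mathcal H\le\sum_{z\in Z}\log G'(z,z)\le\sum_{z\in Z}L'(z,z).$$
Enlarge the last sum to all edges within distance $m$ of a seed or a clock. A cycle through such an edge that visits an unfrozen vertex has at least $R/2$ edges. Lemma 12, (6) and (13) therefore imply
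$$\mathbb E\mathcal H\le C|\Lambda|t^{-1}m^{2d}R^{-\alpha}\le Cp|\Lambda|.$$

Let $\pm\xi_v$ be the two values of $\varphi$ at $v$. Call $v$ *good* if it is unfrozen and $g(v,v)\le k^{1/4}$. The frozen vertices contribute to all the sums $\tilde D$ a total of at most $C|\Lambda|t^{-3/2}R^{2d}\le Cp|\Lambda|$ in expected absolute value. The same bound holds for the vertices with $g(v,v)>k^{1/4}$, since $g(v,v)$ is tame and $\nabla Y\in L^2$. For the good vertices, put
$$V=\sum_{v\text{ good}}|\xi_v|^2g'(v,v).$$
Since freezing decreases Green functions in mean, $\mathbb EV\le C|\Lambda|k^{1/4}/t$.

Let $n$ be the number of seeds. Assign a sign to each seed, and form the signed sum over groups of the contributions of good vertices. Apply Lemma 10 to the positive and the negative groups. Under $\mathbb Q$, the real and imaginary parts of this sum have Laplace transforms at most $\exp(C\rho^2V)$ at every $\rho\in\mathbb R$.

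Under the actual law, the maximum over the $2^n$ choices of signs thus has mean at most
$$\inf_{\rho>0}\frac{n\log2+\mathcal H+C\rho^2V}{\rho}\le C\sqrt{(n+\mathcal H)V}.$$
Averaging and using Cauchy–Schwarz, we obtain
$$\mathbb E\sum_{\text{seeds}}\Big|\sum_{z\in\text{group}}\tilde D(z)\Big|\le Cp|\Lambda|\,k^{7/8}.$$
Under the wired law, each group sum is almost surely determined by finitely many states. Let $\Lambda$ grow and use Fatou's lemma. The variable in (14) has mean at most $Ck^{-1/8}$, which proves (14).

**Step 2: Removing the extra cuts.** Let $e_0$ be a typical seed, with strand $\mathfrak s$. With probability tending to 1, the indices $j_i$ are distinct and the group meets no other group.

Suppose $j<j'$, and that $w_j,w_{j'}$ are free and lie on the same other strand. Given the unoriented configuration and the orientation of $\mathfrak s$, that strand visits $w_{j'}$ before $w_j$ with probability $1/2$. In that case, a swap at $w_{j'}$ makes $\mathfrak s$ return to $w_j$ after at least $j'-j$ edges. By (W1) and (W2), the event considered has probability at most $C(j'-j)^{-\alpha}$. By (13), with probability tending to 1, the edges $e'_{j_i}$ with $w_{j_i}$ free lie on distinct strands, all different from $\mathfrak s$.

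For these edges, $\tilde D$ and $D$ can then differ only because of a cut made by another seed. A given edge is cut in this way with probability at most $pk$. So the probability of meeting such a cut before the first clock is at most $Cpkt=Ck^{-1/2}$. By uniform integrability, we may replace $\tilde D$ by $D$ for these edges in (14).

The edges $e'_{j_i}$ with $w_{j_i}$ not free lie on $\mathfrak s$. By (W1), with probability tending to 1, they all lie within $2m$ edges of $e_0$ along $\mathfrak s$, and this stretch contains no other cut. Their pieces, except the last one, are disjoint parts of this stretch. They contribute $O(m/\sqrt t)$ in probability. The last piece is bounded by the maximum of $k$ uniformly integrable variables, so it is $o(k)$ in probability.

Finally, $h(\operatorname{head}e_j')/h(\operatorname{head}e_0)\to1$ in probability, uniformly in $j\le m$. Thus (14) and Lemma 16 give
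$$\frac1k\sum_{i=1}^k\mathbf 1_{\{w_{j_i}\text{ is free}\}}\Delta(e'_{j_i})\to0$$
in probability. The convergence holds in $L^1$ because $\Delta$ is bounded in $L^2$. Average over the indices to conclude. ∎

**Proof of Theorem 15.** Proposition 17 also holds under $\mathbf P_*$, by absolute continuity and the $L^2$ bound on $\Delta$. Let $Y_s$ be the value of $Y$ at the next switch after time $s$. We first prove the theorem for $Y$ in place of $X$.

Let $F=F_t$ be a uniformly bounded function of $\vec H$ and of the past of the strand up to $e_0$. When $w_j$ is free, a swap at $w_j$ leaves $F$ unchanged and exchanges $\Delta(e_j)$ with $\Delta(e_j')$. By (W2),
$$\mathbf E_*\big[F\,\mathbf 1_{\{w_j\text{ is free}\}}\Delta(e_j)\big]=\mathbf E_*\big[F\,\mathbf 1_{\{w_j\text{ is free}\}}\Delta(e'_j)\big].\tag{15}$$
Average over $j\le m$. The right side tends to 0 by Proposition 17. Since $m=o(\sqrt t)$, we have $\Delta(e_j)-\Delta(e_0)\to0$ in $L^1$, uniformly in $j\le m$. Therefore $\mathbf E_*[Fq\,\Delta(e_0)]\to0$.

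We may also include in $F$ a fixed bounded local function of the configuration, evaluated at a deterministic past time $-st\le0$. Indeed, the strand eventually leaves every bounded set. So the swap at $w_j$ changes this factor with probability tending to 0, on average over $j\le m$. The frequency $q$ is positive and constant along the strand. Hence any bounded $W$ can be approximated in $L^1$ by $q$ times a bounded local function. We conclude that
$$\mathbf E_*[F\,\Delta(e_0)]\to0\tag{16}$$
whenever $F$ is a uniformly bounded function of $\vec H$ and the past, multiplied by $W$ evaluated at time $-st$.

Put $\psi_t(s)=\mathbf E_*[F\,e^{i\theta\cdot(Y_{st}-Y_0)/\sqrt t}]$. The variable $\tau/t$ is exponential with rate $\lambda$, and independent of the configuration. The time needed to reach the head of $e_0$ is negligible on the scale $t$. So (16) says that
$$\int_0^\infty\lambda e^{-\lambda s}\psi_t(s)\,ds-\frac{\lambda}{\lambda+\varsigma/2}\,\mathbf E_*F\longrightarrow0\qquad\text{for every }\lambda>0.\tag{17}$$

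With $F=1$, this shows that $(Y_\tau-Y_0)/\sqrt t$ is small in probability when $\lambda$ is large and $t\to\infty$. For $s\le1/\lambda$, the law of $st+\tau$ has density at most $e$ with respect to that of $\tau$. Write
$$Y_{st}-Y_0=(Y_{st+\tau}-Y_0)-(Y_{st+\tau}-Y_{st}).$$
By stationarity, $(Y_{st}-Y_0)/\sqrt t$ is then small in probability too. Thus the functions $\psi_t$ are asymptotically equicontinuous. By (17) and uniqueness of Laplace transforms,
$$\psi_t(s)-e^{-\varsigma s/2}\,\mathbf E_*F\to0\qquad\text{for every }s.$$
Shift the time origin to $s_{l-1}t$, and take for $F$ the product of $W$ and the first $l-1$ exponentials. Induction on $l$ proves the theorem for $Y$.

It remains to compare $Y$ with $X$. By Proposition 14, write $Y(v)=v+u(v)+\rho(v)$, where $u$ is stationary and $\nabla\rho$ is as small as we wish in $L^2$. Extend $\rho$ to $\mathbb L$ by $\rho(y)=\rho(v(y))$. Its lattice increments are then small in $L^1$.

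Let $\mathcal M(y)$ be the supremum of the averages of the sizes of these increments over boxes centred at $y$. The Poincaré inequality on dyadic boxes gives
$$|\rho(y)-\rho(y')|\le C|y-y'|\,(\mathcal M(y)+\mathcal M(y')).$$
By the maximal ergodic theorem, $\mathcal M$ is small in probability. The values of $u$ and $\mathcal M$ at the next switch, and the distance to that switch, are stationary along the strand. So for every $\eta>0$ there is $K$ such that, for every $s$,
$$\mathbf P_*\Big(|(Y_s-Y_0)-(X_s-X_0)|\le\eta|X_s-X_0|+K\Big)\ge1-\eta.$$
Since $(Y_{st}-Y_0)/\sqrt t$ is tight, its difference from $(X_{st}-X_0)/\sqrt t$ tends to 0 in probability. The theorem follows. ∎

## 6. Questions

The randomness of $\Sigma$ in Theorem 1 comes only from the possible coexistence of several dense phases. Excluding it is closely related to the problem, posed in [DKY14], of showing that the density of the walk is asymptotically deterministic.

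**Problem 18.** Show that $\Sigma=\sigma^2(x)I$ for a deterministic $\sigma(x)>0$.

Our estimates concern typical pieces of the walk. They do not exclude rare, very fast excursions.

**Problem 19.** Prove Theorem 1 in the uniform topology, and show that $\mathbb E|\Gamma_n|^2\le Cn$.

Finally, we let $\delta\to0$ before rescaling time. Brownian behaviour should persist until the walk feels the boundary.

**Conjecture 20.** For $d\ge3$ and $x>1/\mu$, the process $s\mapsto\gamma_\delta(U+\lfloor s\delta^{-2}\rfloor)$ converges to a stationary reflected Brownian motion in $\Omega$.
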